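\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\CL}{Cl}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mydef}[lemma]{Definition}

\title{\sffamily\bfseries A secondary term for the negative Pell equation}
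\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\DD$ be the set of real quadratic discriminants with no prime factor congruent to $3$ modulo $4$. Koymans and Pagano proved Stevenhagen's conjecture that the negative Pell equation is solvable for a proportion $1-\alpha=0.58057\ldots$ of $\DD$. We determine the exact rate of convergence: the proportion up to $X$ is $1-\alpha+c(\log X)^{-1/4}+O((\log X)^{-1/3})$ with an explicit constant $c>0$. We obtain the same expansion for the joint distribution of the narrow and ordinary $2$-class groups. The proof uses the recently established zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $D$ be the discriminant of a real quadratic field and $d$ its squarefree part. The field has a unit of norm $-1$ exactly when
\begin{equation}\label{ePell}
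x^2-dy^2=-1
\end{equation}
is solvable over $\Z$. This forces $D$ to lie in the set $\DD$ of discriminants with no prime factor congruent to $3$ modulo $4$. Let $\DD(X)$ be the set of $D\le X$ in $\DD$, and $\DD^-(X)$ the subset where \eqref{ePell} is solvable. Stevenhagen \cite{Ste} conjectured that
\begin{equation}\label{eSte}
\lim_{X\to\infty}\frac{|\DD^-(X)|}{|\DD(X)|}=1-\alpha,\qquad \alpha=\prod_{j\text{ odd}}(1-2^{-j})=0.41942\ldots.
\end{equation}
Fouvry and Kl\"uners \cite{FK2,FK3} placed all limit points in $[5\alpha/4,2/3]$. Chan, Koymans, Milovic and Pagano \cite{CKMP} raised the lower bound to $0.538$ by finding the distribution of the $8$-rank. Koymans and Pagano \cite{KP} then proved \eqref{eSte} by extending the method of Smith \cite{Smith}.

The convergence in \eqref{eSte} is very slow numerically \cite{Ste,BS}. It is remarked in \cite{KP} that the proof gives an effective rate, but such rates are weak: in a related problem, the refined method of \cite{Smith2} saves $\exp(-c\sqrt{\log\log\log X})$. We find the true size of the error.

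Let $h$ be the multiplicative function on $\DD\cup\{1\}$ with $h(p^*)=1/(2p^*+1)$, where $2^*=8$ and $p^*=p$ for odd $p$. Put $h(p^*)=0$ for $p\equiv3\bmod4$. With $P^+$ denoting the largest prime factor, define
\[
S_y=\sum_{\substack{a,b\in\DD\\P^+(ab)\le y}}\leg abh(a)h(b),\qquad S=\lim_{y\to\infty}S_y,\qquad
\kappa=\frac{(1-S)\sqrt\pi}{\Gamma(1/4)}\prod_p\frac{(1-1/p)^{-1/4}}{1+h(p^*)}.
\]

\begin{theorem}\label{Thm1}
The limit $S$ exists, $\kappa>0$, and
\[
\frac{|\DD^-(X)|}{|\DD(X)|}=1-\alpha+\frac{(1-3\alpha/2)\kappa}{(\log X)^{1/4}}+O\left(\frac1{(\log X)^{1/3}}\right).
\]
\end{theorem}

In particular the proportion exceeds Stevenhagen's constant for all large $X$.

We deduce this from a statement about class groups. Let $G_D=2\CL^+(D)[2^\infty]$, and let $j_D$ be the narrow class of $(\sqrt D)$. For $D\in\DD$ it lies in $G_D$, the quotient $G_D/\langle j_D\rangle$ is $2\CL(D)[2^\infty]$, and \eqref{ePell} is solvable if and only if $j_D=0$. Let $\Lambda$ be a Haar random $(n+1)\times n$ matrix with entries in $2\Z_2$ and rows $\Lambda_0,\dots,\Lambda_n$. Write $\coker\Lambda$ for $\Z_2^n$ modulo the rows, and $\mu_n$ for the law of the pair $(\coker\Lambda,\Lambda_0/2)$. Put $\pi_n=\alpha\prod_{i=1}^n(2^i-1)^{-1}$.

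\begin{theorem}\label{Thm2}
Uniformly over all sets $\A$ of isomorphism classes of pairs,
\[
\frac{|\{D\in\DD(X):(G_D,j_D)\in\A\}|}{|\DD(X)|}=\sum_{n\ge0}\pi_n\mu_n(\A)\left(1-\frac{\kappa(2^n-2)}{(\log X)^{1/4}}\right)+O\left(\frac1{(\log X)^{1/3}}\right).
\]
\end{theorem}

This also gives a secondary term in \cite[Theorem~1.2]{CKMP}. Both theorems rely on the following result, which is so far available only in preprint form.

\begin{theorem}[Quasi-Riemann hypothesis]\label{tQRH}
No Dedekind zeta function vanishes in the half-plane $\operatorname{Re}s>7/8$.
\end{theorem}

For Dirichlet $L$-functions this is due to OpenAI \cite{OAI}. Cureton and Thorner obtained a smaller half-plane for all number fields (see \cite{FSW,Liu}), and the form above follows from the main theorem of Liu \cite{Liu}. Any fixed half-plane would give our asymptotic formulas. The value $7/8$ matters only for the inequality $\kappa>0$, and there only for Dirichlet $L$-functions.

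The secondary term comes from the $4$-rank. The main difficulty is to show that the higher ranks contribute less. This requires control of the $2^k$-rank for $k$ almost as large as the number of prime factors of $D$, so nearly all of these primes must be varied at once. The reflection principles in \cite{Smith,CKMP,KP} only vary primes in special position with respect to the kernel of the R\'edei matrix. In Section~\ref{sAlg} we prove reflection principles for primes in arbitrary position. Their governing fields have degree doubly exponential in $k$, which is why we need Theorem~\ref{tQRH}. Kernel vectors supported on small primes cause a second difficulty. They are usually discarded as non-generic, but here they are as frequent as the secondary term.

Taking differences over cubes of discriminants is Smith's idea. Theorem~\ref{tOdd} extends, in a different language, the treatment of self-pairings in \cite{CKMP,KP}. The presentations we use go back to Koch \cite{Koch}, and our matrix $M$ is the analogue of the colouring matrix of a link, compare \cite{Mor}. Cocycles on a free pro-$2$ group, and the two rounds of Cauchy--Schwarz in Section~\ref{sComb}, appear over function fields in work of Shen \cite{Shen}, which builds on work of Koymans, Pagano and Shusterman. Rates of convergence for corank Markov chains were studied in \cite{KPeff,XZ}.

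We expect that the exponent $1/3$ can be replaced by $3/8$, but we do not prove this. Nor do we settle Stevenhagen's conjecture for a fixed number of prime factors.

\section{Algebraic results}\label{sAlg}
\subsection{Relations and reciprocity}
Let $\PP$ be the set of primes $p\le X$ with $p\not\equiv3\bmod4$. Let $\G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\PP\cup\{\infty\}$. Quadratic characters $\chi_a$ and Hilbert symbols take values in $\{0,1\}$, and $\varepsilon=\chi_{-1}$. We write $[g,g']=gg'g^{-1}g'^{-1}$, and $\delta_v$ for unit vectors.

Fix decomposition groups; Lemma~\ref{lCheb} will specify how. For odd $p\in\PP$ choose a generator $\sigma_p$ of inertia and a Frobenius $F_p$ with $\chi_p(F_p)=0$. At $2$ choose generators $\sigma_2,\sigma_{-1},F_2$ of the local pro-$2$ Galois group dual to $\chi_2,\chi_{-1},\chi_5$, the first two in inertia. We index the real place by $-1$ and let $F_{-1}$ be complex conjugation.

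The $\sigma_v$ with $v\in\PP\cup\{-1\}$ are dual to the basis $\chi_v$ of $H^1(\G,\FF_2)$. So $\G=\F/N$, where $\F$ is the free pro-$2$ group on the $\sigma_v$. Lift each $F_v$ to $\F$. Let $\F_v$ be the free pro-$2$ group on the local generators at the place $v$, with its map to $\F$. The local pro-$2$ Galois group is defined by one relation $r_v\in\F_v$. We take $r_p=[F_p,\sigma_p]\sigma_p^{1-p}$ for odd $p$, and $r_{-1}=F_{-1}^2$. All maps below are continuous.

\begin{lemma}\label{lRec}
\begin{enumerate}
\item The $r_v$, with any one omitted, generate $N$ as a closed normal subgroup.
\item Every $\F$-invariant homomorphism $f:N\to\FF_2$ satisfies $\sum_vf(r_v)=0$.
\item There are elements $k_v\in\F$ with the following property. If $f$ is as in (ii), $\chi$ is a quadratic character, and $\omega:N\to\FF_2$ is a homomorphism with $\omega(gng^{-1})=\omega(n)+\chi(g)f(n)$, then $\sum_v\omega(r_v)=\sum_v\chi(k_v)f(r_v)$.
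\end{enumerate}
\end{lemma}

\begin{proof}
The maps $f$ correspond to the classes in $H^2(\G,\FF_2)$, and $f(r_v)$ is the local invariant at $v$. So (ii) is Hilbert reciprocity. A class with trivial invariants is zero: its embedding problem is solvable over $\Q$ by the Hasse principle, and a quadratic twist of a solution is unramified outside $\PP\cup\{\infty\}$. Hence an $f$ killing all but one $r_v$ is zero, which gives (i). By (i) and (ii) we can write $\prod r_v\equiv\prod[k_v,r_v]$ modulo $N^2[N,N][[N,\F],\F]$. Applying $\omega$ gives (iii).
\end{proof}

A function on $\F$ \emph{descends} if it factors through $\G$. Our functions will be matrix entries of homomorphisms, so by (i) descent can be tested on the $r_v$ with $v\ne2$.

Let $Y$ be a normalized $2$-cocycle on $\F$ with values in $\Z_2$ or a quotient of it, twisted by a quadratic character $\chi$. As $\F$ is free, there is a unique function $\omega$, the \emph{primitive} of $Y$, with
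\[
\omega(\sigma_v)=0,\qquad\omega(gg')=\omega(g)+(-1)^{\chi(g)}\omega(g')+Y(g,g').
\]
Suppose the coefficients are $\FF_2$, or $\Z/4$ twisted by $\varepsilon$. Then every $1$-cocycle on $\F_v$ kills $r_v$. (For $v=2$ and $\Z/4$, Kummer theory shows that the local Galois group has $64$ cocycles, as does $\F_2$.) So $\omega(r_v)$ depends only on $Y|_{\F_v}$. If this restriction is $\chi_a\cup\chi_b$, then $\omega(r_v)=(a,b)_v$.

\subsection{A presentation of the class group}
Let $D\in\DD(X)$, let $P$ be its set of prime factors, and put $s=(-1)^{\chi_D}$ and $s^*=(-1)^\varepsilon s$. For $c\in\Z_2^P$ and $e\in\Z_2^{P\cup\{-1\}}$ let $\psi_c,\psi_e^*:\F\to\Z_2$ be the cocycles for $s$ and $s^*$ with $\psi_c(\sigma_v)=c_v$ and $\psi^*_e(\sigma_v)=e_v$. Missing coordinates are zero. Let $\vartheta_{e,c}$ be the primitive of $\psi_c\cup\psi_e^*$, which is twisted by $\varepsilon$. If $p\in P$, $s(g)=s^*(g)=1$, $\psi_c(g)=x$ and $\psi_e^*(g)=y$, then multiplying out gives
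\begin{equation}\label{eHeis}
(\psi_c,\psi_e^*,\vartheta_{e,c}):\quad[g,\sigma_p]\mapsto(2x,\,2y,\,c_py-e_px+2xy),\qquad\sigma_p^2\mapsto(0,0,-c_pe_p).
\end{equation}
Put $\tilde F_p=F_p\sigma_p^{\chi_D(F_p)}$ for $p\in P$, and $\tilde F_v=F_v$ otherwise. Define matrices $M$ and $M^*$, with rows $v\in P\cup\{2,-1\}$, by
\[
(Mc)_v=\psi_c(\tilde F_v),\qquad(M^*e)_v=\psi_e^*(\tilde F_v).
\]
Modulo $2$, both $P\times P$ blocks are the R\'edei matrix $A=A(D)$, which is symmetric with zero row sums. The row $M_{-1}$ is even, so are the entries $M^*_{p,-1}$ for $p\in P$, and $(M^*e)_{-1}\equiv e_{-1}\bmod2$. For $q\in P$ let $M^\circ$ be the submatrix of $M$ with rows $(P\setminus\{q\})\cup\{-1\}$ and columns $P\setminus\{q\}$.

\begin{prop}\label{pCl}
The row sums of $M$ vanish, and the rows in $P\cup\{-1\}$ satisfy a linear relation with all coefficients odd. Moreover $(G_D,j_D)\cong(\coker M^\circ,M^\circ_{-1}/2)$.
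\end{prop}

\begin{proof}
For $c=(1,\dots,1)$ we have $\psi_c=\chi_D$, which gives the first claim. So we may drop column $q$. Put $E=\Z_2^{P\setminus\{q\}}$. Map $\F$ onto $E\rtimes\{\pm1\}$ by $\sigma_q\mapsto(0,-1)$ and $\sigma_p\mapsto(\delta_p,-1)$ for the other $p\in P$, killing the remaining generators. Then $\tilde F_v\mapsto M_v$ for $v\in P\cup\{-1\}$.

Let $E'$ be the span of the $M_p$ with $p\in P$. Modulo $2E'$, the restriction of our map to $\F_p$ factors through $\Gal(\Q_p^{\rm nr}(\sqrt D)/\Q_p)$ for every $p\in\PP$. So the map descends, and it cuts out an abelian extension of $\Q(\sqrt D)$ unramified at all finite places. Conversely, the Galois group over $\Q$ of the narrow Hilbert $2$-class field is generalized dihedral, and is generated by reflections $\sigma_p$, $p\in P$, each commuting with $F_p$. Hence $\CL^+(D)[2^\infty]=E/2E'$.

The prime above $p$ has class $M_p$, and $j_D=M_{-1}$. Since $j_D$ is the sum of the classes of the ramified primes, $M_{-1}-\sum_{p\in P}M_p\in2E'$. This is the required relation, and it shows that the rows of $M^\circ$ span $E'$. Finally, doubling identifies $E/E'$ with $G_D$.
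\end{proof}

\subsection{Reflection principles}
We now regard $P$ as an index set. Let $V=I\sqcup\{q\}\subseteq P$ have $m$ elements, and call all other indices \emph{fixed}. A \emph{cube} consists of one prime for each index in $P\setminus V$ and two odd primes $p_i^0,p_i^1$ for each $i\in V$, all distinct. We write $q^0,q^1$ for $p_q^0,p_q^1$. Each vertex $\eta\in\{0,1\}^V$ gives a discriminant, assumed to lie in $\DD(X)$. The \emph{top} is $(1,\dots,1)$, the \emph{base} is the face $\eta_q=0$, and $\Delta$ is the alternating sum over the vertices, with sign $+$ at the top.

\begin{mydef}
The colour of a vertex consists of
\begin{itemize}
\item its R\'edei matrix and the residues of its primes modulo $8$;
\item the entries $(v,w)$ of $M$ and $M^*$ with $w\ne q$, modulo $2^{m-\mathbf1_V(v)-\mathbf1_V(w)}$;
\item if $m\ge2$, the values $\chi_w(k_{p_i})$ for fixed $w$ and $i\in V$.
\end{itemize}
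For $m\ge2$ the fine colour also records all these entries modulo $2^{m-1}$. A pair $(e,c)$ is admissible if $e$ and $c$ vanish at $q$ and are even on $I$, and $e|_P$ and $c$ reduce to $\ker A$.
\end{mydef}

Let $R$ be the $\Z_2$-algebra of functions on $\{0,1\}^I$ generated by the $t_i=2\eta_i$. The squarefree monomials in the $t_i$ form a basis, and $R/2R=\FF_2[t_i]/(t_i^2)$. Let $\tau:R\to\Z_2$ be the coefficient of $t_I=\prod_it_i$, which is $2^{1-m}$ times the alternating sum. We constantly use that
\begin{equation}\label{eR}
\text{a function with values in }2^{m-1}\Z_2\text{ lies in }\Z_2t_I+2R.
\end{equation}
For a prime $p\ne q^1$ of the cube, let $1_p$ indicate the vertices of the base at which $p$ occurs. If $p=p_i^0$ or $p_i^1$ with $i\in I$, then $2\cdot1_p\in t_i+2R$.

Let $(e,c)$ be admissible. Viewed as functions of the vertex in the base, $s$ and $s^*$ take values in $R^\times$, and $\psi_c,\psi_e^*$ give cocycles $\Psi,\Psi^*:\F\to R$. Put $\theta=\theta_{e,c}=\tau\circ\vartheta_{e,c}$. These depend only on the base. Let $\Psi'$ be the analogue of $\Psi$ on the opposite face, and put $\chi=\chi_{q^0q^1}$. Then $U=(\Psi'-\Psi)/2$ takes values in $R$, vanishes on the generators, and satisfies
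\[
U(gg')=U(g)+(-1)^{\chi(g)}s(g)U(g')-\chi(g)s(g)\Psi(g').
\]
Let $\theta'$ be the primitive of $\tau(\Psi'\cup\Psi^*)$. Then $\omega=(\theta'-\theta)/2$ is the primitive of the cocycle
\[
Y(g,g')=\tau\big(U(g)s^*(g)\Psi^*(g')\big)-\chi(g)(-1)^{\varepsilon(g)}\theta(g'),
\]
which is twisted by $\varepsilon+\chi$.

Suppose that the R\'edei matrix and the residues modulo $8$ are constant on the cube. Then $\chi$ vanishes on $\F_2$, on $\F_{-1}$, and on $\F_p$ for the primes $p\ne q^0,q^1$ of the cube. Also $s\equiv1\bmod2R$ on $\F_v$ for fixed $v$ and for $v=q^0,q^1$. Write $x_v,x_v',y_v$ for the values of $\Psi,\Psi',\Psi^*$ at $\tilde F_v$. At the vertices where $v$ occurs, these are entries of $Mc$ and $M^*e$. For odd $p\ne q^0,q^1$ in the cube, \eqref{eHeis} gives
\begin{gather}
\Psi(r_p)=2\cdot1_px_p,\quad\Psi^*(r_p)=2\cdot1_py_p,\quad\theta(r_p)=\tau\big(1_p(c_py_p-e_px_p+2x_py_p+\tfrac{p-1}2c_pe_p)\big),\label{eLoc1}\\
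U(r_p)=1_p(x'_p-x_p),\qquad\omega(r_p)=\tau\big(1_p(x_p'-x_p)(y_p-e_p/2)\big).\label{eLoc2}
\end{gather}
Formula \eqref{eLoc1} also holds at $q^0$, and its three functions vanish at $r_{q^1}$. Furthermore
\begin{equation}\label{eLoc3}
\begin{gathered}
U(r_{q^0})=-x_{q^0},\qquad U(r_{q^1})=x'_{q^1},\\
(\Psi,\Psi^*,\theta,U)(r_{-1})=(2x_{-1},\,0,\,-\tau(x_{-1}y_{-1}),\,x'_{-1}-x_{-1}).
\end{gathered}
\end{equation}
At odd primes outside the cube everything vanishes on $r_p$.

Let $\chi_b$ be the product of the $\chi_v$ with $e_v$ odd. For a given colour put
\[
\hat e=e+2\sum_{i\in I}(\gamma_i+\gamma_q)\delta_i,\qquad\gamma_i=\chi_b(k_{p_i}).
\]

\begin{theorem}\label{tEven}
Let $(e,c)$ be admissible. If the colour is constant on the base, then $\Psi,\Psi^*,\theta$ descend modulo $2$. If it is constant on the cube, then
\[
2^{-m}\Delta(e^TMc)\equiv\theta_{\hat e,c}(F_{q^0})+\theta_{\hat e,c}(F_{q^1})\bmod2,
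\]
and the numbers $B_i=2^{1-m}\Delta(Mc)_i$ with $i\in V$ have even sum.
\end{theorem}

\begin{proof}
For $p\in P$, the entries $(Mc)_p$ and $(M^*e)_p$ are even. They are constant modulo $2^m$ if $p$ is fixed, and modulo $2^{m-1}$ otherwise. So the bracket in \eqref{eLoc1} is congruent modulo $2^m$ to an even constant, which is divisible by $4$ if $p$ is not fixed. Descent now follows from \eqref{eR}, \eqref{eLoc1} and \eqref{eLoc3}.

Likewise $U$ descends modulo $\Z_2t_I+2R$. Work modulo $2$ from now on. Then $U|_N=ft_I$ for an invariant homomorphism $f:N\to\FF_2$. We have $f(r_{p_i^0})+f(r_{p_i^1})=B_i$, and $f(r_v)=0$ at all other places; at $2$ this holds because $U$ is a homomorphism on $\F_2$. So $\sum_{i\in V}B_i=0$ by Lemma~\ref{lRec}(ii). The formula for $Y$ shows that $\omega|_N$ is a homomorphism with
\[
\omega(gng^{-1})=\omega(n)+\tau(U(n)\Psi^*(g))=\omega(n)+\chi_b(g)f(n).
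\]
By Lemma~\ref{lRec}(iii), $\sum_v\omega(r_v)=\sum_{i\in I}(\gamma_i+\gamma_q)B_i$.

We compute the left side. In \eqref{eLoc2} the term with $y_p$ is even. So the odd primes other than $q^0,q^1$ contribute $2^{-m}\sum e_p\Delta(Mc)_p$. On $\F_2$ the homomorphism $U$ is unramified, so $\omega(r_2)=e_2\tau(U(F_2))$. Next $\omega(r_{-1})=Y(F_{-1},F_{-1})=e_{-1}\tau(U(F_{-1}))$. In both cases $\tau(U(F_v))=2^{-m}\Delta(Mc)_v$.

At $q^0$ or $q^1$ let $\sigma$ be the inertia generator, and take the Frobenius $F$ with $\chi(F)=0$. The functions $\Psi,\Psi^*,\theta,U,\omega$ vanish at $\sigma$. Comparing $F\sigma$ with $\sigma F$ gives
\[
\omega([F,\sigma])=\theta(F)+\tau(\Psi(F)\Psi^*(F)).
\]
Modulo $2R$, the values $\Psi(F)$ and $\Psi^*(F)$ are $(Mc)_q$ and $(M^*e)_q$ on one of the two faces. So they are multiples of $t_I$, and zero if $m=1$. Hence the last term vanishes. We have proved the stated congruence with $e$ and $\hat e$ interchanged. This is equivalent, as $\hat{\hat e}-e$ is divisible by $4$.
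\end{proof}

The pair $e=c=2a$ gives no information in Theorem~\ref{tEven}. The next theorem computes one more binary digit.

\begin{theorem}\label{tOdd}
Let $m\ge2$, let $a\in\{0,1\}^P$ reduce to $\ker A$ with $a_q=0$, and take $e=c=2a$. If the fine colour is constant on the base, then $\Psi,\Psi^*,\theta$ descend modulo $4$. If it is constant on the cube, then
\[
2^{2-m}\Delta(a^TMa)\equiv\theta(F_{q^0})+\theta(F_{q^1})\bmod4,
\]
and all three terms are even.
\end{theorem}

\begin{proof}
Now all entries of $Mc$ and $M^*e$ are constant modulo $2^m$, and those in the rows $P\cup\{-1\}$ are divisible by $4$. By \eqref{eR}--\eqref{eLoc3}, the functions $\Psi,\Psi^*,\theta$ descend modulo $4$, and $U$ descends modulo $2\Z_2t_I+4R$. As $\Psi^*$ takes even values at each vertex, $\tau(2t_I\Psi^*)\equiv0\bmod4$. So $Y$ descends modulo $4$. To apply reciprocity we must remove the twist by $\chi$.

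For $i\in I$ let $\Psi_i,U_i$ be the reductions modulo $2R$ of the functions attached to the vector $2\delta_i$. They take values in $t_i(R/2R)$. By the same formulas they descend, and $\Psi_i$ vanishes on $\F_{q^0}$, $\F_{q^1}$ and $\F_{-1}$. Write $\langle f,f'\rangle=\tau(ff')$, and form cup products with this invariant pairing. Since $t_i^2=0$ in $R/2R$, we have modulo $2$
\begin{gather*}
\Psi\equiv\Psi^*\equiv\sum_{i\in I}a_i\Psi_i,\qquad U\equiv\sum_{i\in I}a_iU_i,\qquad\theta\equiv\sum_{i<j}a_ia_j\langle\Psi_i,\Psi_j\rangle,\\
Y\equiv\sum_{i<j}a_ia_jY_{ij},\qquad Y_{ij}=U_i\cup\Psi_j+U_j\cup\Psi_i+\chi\cup\langle\Psi_i,\Psi_j\rangle.
\end{gather*}
The pair $(\Psi_i,U_i)$ is a cocycle for the action $g(f_0,f_1)=s(g)(f_0,f_1+\chi(g)f_0)$. Apply the two bilinear forms
\[
\langle f_0,f_1'\rangle+\langle f_1,f_0'\rangle\quad\text{and}\quad\langle f_1,f_0'+f_1'\rangle
\]
to the cup product of $(\Psi_i,U_i)$ and $(\Psi_j,U_j)$, and call the resulting $2$-cochains $C_1$ and $C_2$. The action of $g$ adds $\chi(g)$ times the first form to the second, so $dC_2=\chi\cup C_1$. Expanding gives $C_1=Y_{ij}+d\langle\Psi_i,U_j\rangle$. Therefore
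\[
Y'_{ij}(g,g')=\big\langle U_i(g),\,s(g)\big(U_j(g')+(1+\chi(g))\Psi_j(g')\big)\big\rangle+\chi(g)\langle\Psi_i(g'),U_j(g')\rangle
\]
satisfies $dY'_{ij}=\chi\cup Y_{ij}$. It follows that $\Omega=Y+2\sum_{i<j}a_ia_jY_{ij}'$ is a cocycle modulo $4$ for the twist $\varepsilon$, and it descends. Its primitive $\tilde\omega$ restricts to a homomorphism on $N$ that is invariant up to sign.

The $Y'_{ij}$ contribute nothing to $\tilde\omega(r_v)$. At a prime with index $l\in I$, descent shows that the values of all $\Psi_j,U_j$ on $\F_v$ are killed by $t_l$. So they are multiples of $t_l$ and pair to zero. At the other finite places $Y'_{ij}$ is a cup product of unramified homomorphisms. At the real place the $U_j$ are multiples of $t_I$.

It remains to treat $Y$. By \eqref{eLoc2}, the odd primes other than $q^0,q^1$ contribute $2^{2-m}\sum a_p\Delta(Ma)_p$, each local term being even. On $\F_2$ the cocycle $\Psi^*/2$ takes values in $R$, and we get the same formula as in Theorem~\ref{tEven}, doubled: $\tilde\omega(r_2)=2a_2\tau(U(F_2))=2^{2-m}a_2\Delta(Ma)_2$. Also $Y(F_{-1},F_{-1})\equiv0\bmod4$. On $\F_{q^0}$ and $\F_{q^1}$ both $\Psi$ and $\Psi^*$ lie in $2R$. There the first term of $Y$ is twice a cup product of unramified homomorphisms, and $\theta$ is an unramified homomorphism to $2\Z/4\Z$. So these places contribute $\theta(F_{q^0})$ and $\theta(F_{q^1})$. All $\tilde\omega(r_v)$ are even, and Lemma~\ref{lRec}(ii) applied to $\tilde\omega/2$ finishes the proof.
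\end{proof}

\begin{prop}\label{pTop}
Suppose that all vertices other than the top have the same colour. Then the top has this colour if and only if
\begin{equation}\label{eTop1}
\chi_w(F_{q^1})=\chi_w(F_{q^0})\quad\text{for $w=2$ and all primes $w\ne q^0,q^1$ of the cube.}
\end{equation}
The same holds for fine colours if we add the conditions
\begin{equation}\label{eTop2}
\theta_{2\delta_i,2\delta_j}(F_{q^1})\equiv\theta_{2\delta_i,2\delta_j}(F_{q^0})\bmod2\qquad(i,j\in I).
\end{equation}
\end{prop}

\begin{proof}
Condition \eqref{eTop1} says that the R\'edei matrix and the residues are constant. Assume this, and let $c$ be $\delta_w$ with $w$ fixed, or $2\delta_w$ with $w\in I$. Then $\Psi$, $\Psi'$ and $U$ still take values in $R$. Since $x'_v-x_v=2U(\tilde F_v)$, we see that $\Delta(Mc)_v$ is divisible by $2^m$ for fixed $v$, and by $2^{m-1}$ for $v\in I$. Also $\Delta(Mc)_q=2^{m-1}\tau(x'_{q^1}-x_{q^0})$. The same argument applies to $M^*$, which proves the first claim.

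Twisting by $\varepsilon$ changes neither $\Psi$ nor $U$ modulo $2R$. So $\Delta M\equiv\Delta M^*\bmod2^{m-1}$ on $V\times I$. By the two conclusions of Theorem~\ref{tEven}, this block vanishes modulo $2^{m-1}$ if and only if \eqref{eTop2} holds.
\end{proof}

We now show that these governing functions are non-trivial. Write $\sigma_i=\sigma_{p_i^1}$ for $i\in I$.

\begin{lemma}\label{lComm}
Let $i,j,k\in I$ be distinct, let $l\in P\setminus V$, and let $v,w\in(P\setminus V)\cup\{-1\}$. There are elements $\hh$ of the Frattini subgroup of $\F$ with the following values modulo $2$, for all admissible $(e,c)$ and all $a$ as in Theorem~\ref{tOdd}.
\[
\begin{array}{c|c|c|c}
\text{type}&\text{range}&\theta_{e,c}(\hh)&\frac12\theta_{2a,2a}(\hh)\\\hline
0&m=1&e_vc_v\ \text{ or }\ e_vc_w+e_wc_v&\\
1&m\ge2&e_{-1}c_l&0\\
2&m\ge3&e_{-1}c_j/2&a_ia_j\\
3&m\ge2&(e_lc_j+e_jc_l)/2+2^{m-2}e_lc_l&0\\
4&m=3&(e_ic_j+e_jc_i)/4&\\
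4&m\ge4&((e_i+e_k)c_j+e_j(c_i+c_k))/4&
\end{array}
\]
Every homomorphism that kills one of the $\sigma_i$, $i\in I$, kills $\hh$. If $\psi_c(g)$ is even, then $\theta_{e,c}(g\hh)\equiv\theta_{e,c}(g)+\theta_{e,c}(\hh)\bmod2$. For types $1$--$3$ and $e=c=2a$ this holds modulo $4$.
\end{lemma}

\begin{proof}
For type $0$ take $\sigma_v^2$ or $[\sigma_v,\sigma_w]$. The characters $s$ and $s^*$ are trivial on $[\sigma_{-1},\sigma_i]$, $\sigma_l\sigma_{q^0}$ and $[\sigma_i,\sigma_k]$. The values of $(\Psi,\Psi^*)$ on these three elements are
\[
(0,\ e_{-1}-e_i)\,t_i,\qquad(c_l,\ e_l),\qquad\tfrac12(c_i-c_k,\ e_i-e_k)\,t_it_k.
\]
By \eqref{eHeis}, replacing $g$ with $[g,\sigma_{i'}]$ multiplies these values by $t_{i'}$.

For type $1$, start from the first element, do this for all unused indices of $I$, and finally take the commutator with $\sigma_l$. For types $2$, $3$ and $4$ with $m\ge4$ in the last case, start from the first, second and third element respectively, and do this for all unused indices of $I$, ending with $j$. For type $4$ with $m=3$ take $[\sigma_i\sigma_j,\sigma_j]$. The table follows from \eqref{eHeis} applied to the last commutator. For instance, in type $3$ the exact value is $(c_je_l-e_jc_l)/2+2^{m-2}c_le_l$.

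In all cases $\Psi^*(\hh)\in\Z_2t_I$. For types $1$--$3$ and $e=2a$ it lies in $2\Z_2t_I$. Since $\tau(t_If)$ is a value of $f$, this gives the last two claims.
\end{proof}

\subsection{Left and right kernels}\label{ssKer}
Fix $D$ and $q\in P$. The space $W=\{a\in\ker A:a_q=0\}$ has dimension $n=\rk_4\CL^+(D)$. Choose a basis $a_1,\dots,a_n$, lifted to vectors with entries in $\{0,1\}$, and put $a_0=\delta_{-1}$. Split $P\setminus\{q\}=\Pi\sqcup C$ so that $W\to\FF_2^\Pi$ is bijective. As $A$ is symmetric, the block $A_{CC}$ is invertible.

There are unique vectors $e_r$ for $0\le r\le n$ and $c_s$ for $1\le s\le n$ that agree with $a_r$ and $a_s$ outside $C$ and satisfy $(e_r^TM)_C=0$ and $(Mc_s)_C=0$. They reduce to $a_r$ and $a_s$ modulo $2$. Put $\Lambda_{rs}=e_r^TMc_s\in2\Z_2$. These vectors bring $M^\circ$ into block diagonal form with blocks $M_{CC}$ and $\Lambda$. So Proposition~\ref{pCl} gives
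\begin{equation}\label{eLam}
(G_D,j_D)\cong(\coker\Lambda,\Lambda_0/2).
\end{equation}
If $M$ is replaced by $M+Z$ with $Z$ even, then $c_s$ changes by $-(M+Z)_{CC}^{-1}(Zc_s)_C$, and similarly for $e_r$. Hence $\Lambda_{rs}$ changes by
\begin{equation}\label{eSchur}
e_r^TZc_s-(e_r^TZ)_C\,(M+Z)_{CC}^{-1}\,(Zc_s)_C.
\end{equation}

Let $T\subseteq P$ be a set of odd primes containing $q$, put $T'=T\setminus\{q\}$, and suppose that $a_1$ vanishes on $T$. We shall need to know how $e_1$ and $c_1$ differ modulo $4$. Let $b$ be the product of the primes in the support of $a_1$, and define $u=u(D)\in\FF_2^{T'}$ by
\[
u_p=(e_{1,p}+c_{1,p})/2+\chi_b(k_p)+\chi_b(k_q).
\]
Let $\rho_b$ be the primitive of $\varepsilon\cup\chi_b$. It descends because $(-1,b)_v=0$ for all $v$. Put $\nu_p=\rho_b(F_p)+a_{1,p}(p-1)/4$ for odd $p$, and $\nu_2=0$. For $\lambda\in\FF_2^P$ put $\ell(\lambda)=\lambda_2$ if $2\in P$, and $\ell(\lambda)=\sum_p\lambda_p\chi_p(F_2)$ otherwise.

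\begin{prop}\label{pU}
There is $\iota\in\FF_2$ such that, whenever $\lambda$ is supported on $C$ and $A\lambda$ is supported on $T$,
\[
\sum_{p\in T'}u_p(A\lambda)_p=\sum_{p\in P}\lambda_p\nu_p+\iota\ell(\lambda).
\]
\end{prop}

\begin{proof}
Write $c=c_1$, lift $\lambda$ to $\{0,1\}^P$, and work modulo $4$ with $\vartheta=\vartheta_{c,\lambda}$. The cocycle $\psi_c^*\equiv\psi_c+2\rho_b$ descends. We have $\psi_\lambda|_N=2f$, where $f(r_p)=(A\lambda)_p$ for $p\in T$ and $f(r_v)=0$ otherwise. So $\vartheta|_N$ is a homomorphism with $\vartheta(gng^{-1})=\pm\vartheta(n)+2\chi_b(g)f(n)$.

For $p\in C$ we have $(M^*c)_p\equiv2\rho_b(F_p)$. Hence \eqref{eHeis} gives $\vartheta(r_p)=c_p(M\lambda)_p+2\lambda_p\nu_p$ for odd $p\in P$, and this is even. Also $\vartheta(r_{-1})=0$, so $\vartheta(r_2)$ is even by Lemma~\ref{lRec}(ii).

The value $\vartheta(r_2)$ is linear in $\psi_\lambda|_{\F_2}$. This restriction is $\lambda_2\chi_D+(M\lambda)_2\chi_5$ if $2\in P$, and is $\psi_\lambda(F_2)$ times a cocycle independent of $\lambda$ otherwise. So $\vartheta(r_2)=c_2(M\lambda)_2+2\iota\ell(\lambda)$ with $\iota$ independent of $\lambda$; the relevant coefficient is even since it reduces to $(D,b)_2=0$ or $(5,b)_2=0$. Lemma~\ref{lRec}(iii) for $\vartheta/2$ now gives
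\[
\tfrac12c^TM\lambda+\sum_p\lambda_p\nu_p+\iota\ell(\lambda)\equiv\sum_{p\in T}\chi_b(k_p)(A\lambda)_p\bmod2.
\]
Subtract $\frac12e_1^TM\lambda=0$, and use that the entries of $A\lambda$ sum to zero.
\end{proof}

\section{A combinatorial result}\label{sComb}
Let $f$ be a complex function on a product of sets, and let $x^0,x^1$ be two points. Put $x^\eta=(x_i^{\eta_i})_i$. Write $\square f(x^0,x^1)$ for the product of the $f(x^\eta)$ over all $\eta$, with the factors of odd weight conjugated. Call two points \emph{disjoint} if they differ in every coordinate.

\begin{lemma}\label{lCS}
Let $X_1,\dots,X_m$ be finite non-empty sets. All functions below are defined on their product and bounded by $1$. Suppose that for each $x^0$ there are functions $g,w_1,\dots,w_m$, with $w_i$ independent of the $i$-th coordinate, such that
\begin{enumerate}
\item $\square f(x^0,x)=g(x)w_1(x)\cdots w_m(x)$ for all $x$ disjoint from $x^0$;
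\item $|\EE_{q\in X_m}\square g(\cdot,q)(y^0,y^1)|\le\epsilon$ for all disjoint $y^0,y^1\in X_1\times\dots\times X_{m-1}$.
\end{enumerate}
Then $|\EE f|^{2^m}\le\epsilon^{1/2^{m-1}}+3\sum_{j=1}^m|X_j|^{-1/2^j}$.
\end{lemma}

\begin{proof}
Applying Cauchy--Schwarz $m$ times gives the box norm inequality $|\EE f|^{2^m}\le\EE\,\square f(x^0,x)$, see \cite{Gow}. Replacing $\square f$ by $gw_1\cdots w_m$ costs at most $2\sum|X_j|^{-1}$.

Fix $x^0$. Let $S_j$ be the average obtained from $gw_{j+1}\cdots w_m$ by applying $\square$ in the first $j$ coordinates and replacing the terms that are not disjoint in these coordinates by zero. Cauchy--Schwarz in the $j$-th coordinate removes $w_j$ and gives $|S_{j-1}|^2\le|S_j|+|X_j|^{-1}$. By (ii), $|S_{m-1}|\le\epsilon$. The resulting bound for $|S_0|$ proves the lemma.
\end{proof}

\section{Prime divisors}
From now on $X$ is large, and
\[
L=\log\log X,\qquad L_0=L/\sqrt{\log L},\qquad y=\exp(L^{10}).
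\]
Note that $2^{L_0}=(\log X)^{o(1)}$, and recall that $|\DD(X)|\asymp X/\sqrt{\log X}$. Primes up to $y$ are called \emph{small}. Cut $(y,\infty)$ into intervals $(z,z+z(\log X)^{-2}]$.

\begin{mydef}
A box is a subset of $\DD(X)$ of the form $\B=\{d\}\times X_1\times\dots\times X_s$, embedded by multiplication. Here $d$ has at most $L_0$ prime factors, all small, $s\ge1$ and $\omega(d)+s\le10L$. The $X_i$ are the sets of primes congruent to $1$ modulo $4$ in $s$ distinct intervals. The depth of $\B$ is the largest $K\le s$ such that the left endpoints $z_1<\dots<z_K$ of the $K$ highest intervals satisfy $\log z_j\ge2^{K+j}L^{10}$.
\end{mydef}

\begin{prop}\label{pBox}
The boxes are disjoint and cover all but $O(X/\log X)$ elements of $\DD(X)$. Writing $K(\B)$ for the depth, we have
\[
\sum_\B4^{-K(\B)}|\B|\ll|\DD(X)|\,L^4(\log X)^{-0.335}.
\]
\end{prop}

\begin{proof}
At most $2^{-10L}\sum_{n\le X}2^{\omega(n)}$ integers have more than $10L$ prime factors. At most $X(\sum_{p\le y}1/p)^{\lceil L_0\rceil}/\lceil L_0\rceil!$ have more than $L_0$ small ones. Those with two prime factors in one interval number $O(XL/\log^2X)$, as do those whose product set extends beyond $X$. The remaining integers with $s=0$ are below $y^{L_0}$. This proves the first claim.

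If $\B$ has depth $K$, then for some $1\le j\le K+1$ its elements have at most $K+1-j$ prime factors above $z=\exp(2^{K+j+2}L^{10})$. Put $t=0.33$. The standard upper bound for sums of multiplicative functions \cite[Chapter~III.3]{Ten} shows that the number of such $D$ is at most
\[
t^{j-K-1}\sum_{D\in\DD(X)}t^{|\{p\mid D\,:\,p>z\}|}\ll t^{j-K}|\DD(X)|\left(\frac{\log z}{\log X}\right)^{0.335}.
\]
Multiply by $4^{-K}$ and sum over $j$ and $K$. The sums converge, as $2^{0.335}<4t$ and $2^{0.335}t<1$.
\end{proof}

\section{Equidistribution of Legendre symbol matrices}
Let $E/\Q$ be Galois of degree $n$. By Theorem~\ref{tQRH} and the argument of Lagarias and Odlyzko (see \cite[Theorem~1.1]{FSW}), the number of primes up to $x$ with Frobenius in a class $\mathcal C$ is
\begin{equation}\label{eCheb}
\frac{|\mathcal C|}n\operatorname{li}(x)+O\big(x^{9/10}n\log|2\Delta_E|\big),
\end{equation}
with an absolute constant. Recall also that $\log|\Delta_E|\le n(\log n+\sum_{p\mid\Delta_E}\log p)$. Our governing functions are not class functions, so we need the following variant.

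\begin{lemma}\label{lCheb}
The decomposition groups can be chosen so that the following holds. Let $X_i$ be a factor of a box, with left endpoint $z$. Let $\Gal(E/\Q)$ be a quotient of $\G$ of order at most $z^{1/100}$, with $\sqrt{-1}\in E$ and at most $L^2$ ramified primes. If $g$ is a function on $\Gal(E/\Q(\sqrt{-1}))$ with mean zero and $|g|\le1$, then $\EE_{p\in X_i}g(F_p)\ll z^{-1/25}$.
\end{lemma}

\begin{proof}
Conjugate the decomposition groups by independent Haar random elements of $\G$. We have $\log X=z^{o(1)}$. By \eqref{eCheb}, $|X_i|=z^{1-o(1)}$, and the expected proportion of $p\in X_i$ with $F_p$ equal to a given element is $2/[E:\Q]+O(z^{-1/20})$. By Hoeffding's inequality, a further deviation of $z^{-1/20}$ has probability at most $\exp(-z^{4/5})$. Each group is generated by the $\sigma_v$ at its ramified primes, so there are at most $X^{L^2}(n!)^{L^2+1}$ fields of degree $n$. A union bound over intervals, fields and elements gives a choice with no such deviation. Now sum over the elements.
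\end{proof}

\begin{lemma}\label{lLeg}
Freeze some primes of a box, including the small ones. Consider the bits $\chi_w(F_p)$, where $p$ is not frozen and $w$ is $2$ or another prime of $D$, with each unordered pair taken once. If $b>1$ is a product of frozen primes, we may add the bits $\rho_b(F_p)$. These bits are independent and uniform, up to an error $O(\exp(-L^9))$ in total variation.
\end{lemma}

\begin{proof}
A non-trivial character of these bits involves some $p$ that is not frozen. Fix all other primes. The resulting function of $F_p$ changes sign under right multiplication by $[\sigma_{-1},\sigma_l]$ with $l\mid b$ if it involves $\rho_b$, and by some $\sigma_w$ otherwise. So Lemma~\ref{lCheb} applies. There are $2^{O(L^2)}$ characters.
\end{proof}

Delete from $A$ the row and column of one prime that is not small. Up to the error above, the entries on and above the diagonal are then independent and uniform, except for the off-diagonal entries between small primes. A uniform symmetric matrix has corank at least $r$ with probability $O(2^{-r^2/2})$, by a union bound over subspaces. Hence
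\begin{equation}\label{eCork}
\text{each principal submatrix has corank at most $2L_0$, except with probability $O(\log^{-2}X)$.}
\end{equation}

Let $\B$ have depth $K>2L_0+10$, and let $T_0$ be the set of its $K$ highest indices. Call a non-zero vector of $\ker A$ \emph{sparse} if it has at most two non-zero entries on $T_0$. Call $A$ \emph{generic} if $n\le2L_0$ and there is at most one sparse vector.

Let $A$ be generic. If the sparse vector has exactly one non-zero entry on $T_0$, remove that index from $T_0$ to obtain $T$. Otherwise put $T=T_0$. Let $q$ be the highest index in $T$, and use the notation of Section~\ref{ssKer}. Since $(1,\dots,1)\in\ker A$, we have the following.
\begin{itemize}
\item[(G1)] The space $W_0=\{a\in W:a|_{T}=0\}$ has dimension at most one.
\item[(G2)] The space $W|_{T'}$ contains neither a unit vector nor $(1,\dots,1)$.
\end{itemize}
Choose the basis and $C$ in terms of $A$ alone, with $a_1$ spanning $W_0$ if $W_0\ne0$. Let $\beta_p$ be the diagonal entry of $A_{CC}^{-1}$ for $p\in C$, and $0$ for $p\notin C$. Put $u^*=(1+\beta_p)_{p\in T'}$. Call $D$ \emph{generic} if $A(D)$ is generic, and either $W_0=0$ or neither $u(D)$ nor $u(D)+u^*$ lies in $W|_{T'}$.

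\begin{prop}\label{pGen}
The proportion of $D\in\B$ that are not generic is at most
\[
4^{-K}(\log X)^{o(1)}+O(1/\log X).
\]
\end{prop}

\begin{proof}
Two sparse vectors are supported on a set $J$ consisting of $P\setminus T_0$ and four indices of $T_0$. There are at most $K^4$ such sets. By \eqref{eCork} we may assume that $\ker A_{JJ}$ contains at most $4^{2L_0}$ pairs of vectors. A given independent pair is killed by $K-5$ further random rows with probability $4^{5-K}$. This deals with $A$.

For $u$, fix one of the $K+1$ possible sets $T$, and freeze the primes in $J=P\setminus T$. We may assume that $A_{JJ}$ has corank at most $2L_0$. This leaves at most $2^{2L_0}$ candidates for $a_1$, and each lies in $\ker A$ with probability $2^{-|T'|}$.

Now also fix $A$ and the residues modulo $8$. The $\nu_p$ with $p\in T'$ remain independent and uniform, and the other $\nu_p$ are frozen or irrelevant. The vectors $\lambda$ in Proposition~\ref{pU} form a space whose projection to $\FF_2^{T'}$ has dimension at least $|T'|-2L_0-n$. Each $A\lambda$ is orthogonal to $W$. So if $u\in W|_{T'}$ or $u+u^*\in W|_{T'}$, then $\sum\lambda_p\nu_p$ is one of four prescribed linear forms on this space. This has probability $O(2^{4L_0-|T'|})$.
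\end{proof}

We next find the secondary term for the $4$-rank.

\begin{theorem}\label{t4}
The limit $S$ exists. Uniformly for functions $\phi$ on $\Z_{\ge0}$ with $|\phi|\le1$,
\[
\EE_{D\in\DD(X)}\phi(\rk_4\CL^+(D))=\sum_{n\ge0}\pi_n\phi(n)\left(1-\frac{\kappa(2^n-2)}{(\log X)^{1/4}}\right)+O\big((\log X)^{-3/8+o(1)}\big).
\]
\end{theorem}

\begin{proof}
Let $z<z'\le2z$. Sorting the terms by their largest prime $p$ gives
\[
S_{z'}-S_z=2\sum_{a\ge1,\,b>1}\leg abh(a)h(b)\sum_{\max(z,P^+(ab))<p\le z'}\leg bph(p)\ll z^{-1/10}\log^2z
\]
by \eqref{eCheb}. So $S$ exists and $S_y=S+O(1/\log X)$.

Adding a random row and column to a symmetric matrix acts on the corank by the Markov operator
\[
\mathsf T\phi(n)=2^{-n-1}\phi(n+1)+2^{-n-1}\phi(n)+(1-2^{-n})\phi(n-1),
\]
see \cite[Lemma~4]{Mac}. It is self-adjoint on $L^2(\pi)$, where $\pi=(\pi_n)$ is a probability measure. With $x=2^n$ and $\tilde x=(-2)^n$ we have
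\[
\mathsf Tx=\tfrac12x+1,\quad\mathsf Tx^2=\tfrac14x^2+\tfrac94x,\quad\mathsf T\tilde x=-\tfrac12\tilde x,\quad\mathsf T(x\tilde x)=-\tfrac14x\tilde x-\tfrac54\tilde x.
\]
So $1,\pm\frac12,\pm\frac14$ are eigenvalues, and the eigenfunction $x-2$ has squared norm $2$. A direct summation gives $\operatorname{tr}\mathsf T^2=5/3$. The squares of the other eigenvalues therefore sum to $1/24<1/16$. We claim that
\begin{equation}\label{eSpec}
\mathsf T^{s-1}\phi(n)=\langle\phi,1\rangle+2^{-s}\langle\phi,x-2\rangle(2^n-2)+b_\phi(-2)^{n-s}+O(4^{-s}8^n)
\end{equation}
with $b_\phi\ll1$. For $n\le5$ this follows from the spectral theorem. For $n\ge6$ it follows by induction on $s$, since there $\mathsf Tx^3=\frac18x^3+\frac{35}8x^2\le\frac14x^3$.

By Lemma~\ref{lLeg}, the average of $\phi$ over a box is $\EE\,\mathsf T^{s-1}\phi(n_d)+O(\exp(-L^9))$. Here $n_d\le\omega(d)$ is the corank of the block of small primes, with a uniformly random diagonal. Counting kernel vectors gives
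\[
\EE\,2^{n_d}=2^{-\omega(d)}\sum_{d=abc}\leg ab,
\]
where $a,b,c\in\DD\cup\{1\}$. Insert \eqref{eSpec} and sum over boxes. By Proposition~\ref{pBox} we may extend the sum to all $D=dd'\le X$ with $\omega(d)\le L_0$ and $d'$ free of small primes, at a cost of $X(\log X)^{-1+o(1)}$.

For $|t|\le1$ put $H(t)=\prod_p(1+t\mathbf1_{p\not\equiv3\,(4)}/p^*)(1-1/p)^{t/2}$. Apply the Selberg--Delange method \cite[Chapter~II.5]{Ten} and remove the small primes by convolution. As $\log d\le L^{11}$, this gives
\[
\sum_{d'\le X/d}t^{\omega(d')}=\frac Xd(\log X)^{t/2-1}\Bigg(\frac{H(t)}{\Gamma(t/2)}\prod_{\substack{p\le y\\p\in\PP}}\Big(1+\frac t{p^*}\Big)^{-1}+O\Big(\frac{L^{O(1)}}{\log X}\Big)\Bigg).
\]
With $t=-\frac12$ and $t=\frac14$, the last two terms of \eqref{eSpec} contribute $O(X(\log X)^{-7/8+o(1)})$. For the second term take $t=\frac12$. The $d$ with $\omega(d)>L_0$ are negligible in the sum
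\[
\prod_{\substack{p\le y\\p\in\PP}}\Big(1+\frac1{2p^*}\Big)^{-1}\sum_{P^+(d)\le y}\frac{\EE\,2^{n_d}-2}d=\sum_{\substack{a,b\ge1\\P^+(ab)\le y}}\leg abh(a)h(b)-2\prod_{p\le y}(1+h(p^*))=S_y-1.
\]
Finally $|\DD(X)|=H(1)X(\pi\log X)^{-1/2}(1+O(1/\log X))$, and $H(\frac12)/H(1)$ is the product in the definition of $\kappa$.
\end{proof}

\section{Proof of main theorems}
We prove the two asymptotic formulas by a sequence of reductions. The inequality $\kappa>0$ is left to Section~\ref{sConst}.

\begin{prop}\label{pMain}
Let $\B$ be a box of depth $K$. Uniformly in $\B$ and $\A$,
\[
\EE_{D\in\B}\big(\mathbf1_\A(G_D,j_D)-\mu_{\rk_4\CL^+(D)}(\A)\big)\ll4^{-K}(\log X)^{o(1)}+1/\log X.
\]
\end{prop}

\begin{proof}[Proof that Proposition~\ref{pMain} implies the formulas in Theorems~\ref{Thm1} and~\ref{Thm2}]
Sum over boxes with Proposition~\ref{pBox}, and apply Theorem~\ref{t4} to $\phi(n)=\mu_n(\A)$. This gives Theorem~\ref{Thm2}.

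Almost surely the left kernel of $\Lambda$ is spanned by one primitive vector. Its reduction is uniform among the non-zero vectors of $\FF_2^{n+1}$, and $\Lambda_0/2$ vanishes in $\coker\Lambda$ exactly when this reduction is $\delta_0$. So the event $j_D=0$ has $\mu_n(\A)=1/(2^{n+1}-1)$. Then $\sum\pi_n\mu_n(\A)=\sum\pi_{n+1}=1-\alpha$, and
\[
\sum_n\pi_n\frac{2^n-2}{2^{n+1}-1}=\frac12-\frac32(1-\alpha)=\frac{3\alpha}2-1.\qedhere
\]
\end{proof}

Proposition~\ref{pMain} is trivial if $K\le2L_0+10$, so assume otherwise. A character of the additive group of $(n+1)\times n$ matrices over $2\Z_2$ has \emph{level} $k$ if $k$ is minimal such that it depends only on the matrix modulo $2^k$.

\begin{prop}\label{pChar}
Let $A$ be generic, and let $\Xi$ be a character of level $k$ with $2\le k\le|T|-1$. Let $\B'$ be the set of $D\in\B$ with $A(D)=A$. If $k\ge3$ and $W_0\ne0$, restrict $\B'$ further by prescribing a value of $u(D)$ that makes $D$ generic. Then
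\[
\sum_{D\in\B'}\Xi(\Lambda(D))\ll\exp(-L^8)|\B|.
\]
\end{prop}

\begin{proof}[Proof that Proposition~\ref{pChar} implies Proposition~\ref{pMain}]
Fix a generic $A$ and put $k=|T|-1\ge K-2$. The matrix $\Lambda$ modulo $2^k$ determines whether $2^{k-1}$ kills $\coker\Lambda$. If so, it also determines the pair \eqref{eLam}. Counting surjections onto $\Z/2^k$ shows that the opposite event has Haar measure at most $2^{n+2}4^{-k}$.

So it suffices to compare the average of $\phi(\Lambda(D))$ with the Haar mean of $\phi$, for functions $\phi$ of $\Lambda\bmod2^k$ with values in $[0,1]$. Let $\phi_2$ be the conditional mean of $\phi$ given $\Lambda\bmod4$. The non-trivial characters in $\phi_2$ have level $2$, and we sum them over all $D$ with $A(D)=A$. The characters in $\phi-\phi_2$ have level at least $3$, and we sum them over the generic $D$ only. There are $\exp(O(L^3))$ triples $(A,u,\Xi)$. As $|\phi-\phi_2|\le1$, Proposition~\ref{pGen} bounds what remains.
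\end{proof}

Write $\ee(x)=\exp(2\pi ix)$ for $x\in\Q_2/\Z_2$. The next lemma is our source of cancellation.

\begin{lemma}\label{lCancel}
Let $V=I\sqcup\{q\}\subseteq T_0$ have $m$ elements, with $q$ the highest. Freeze all other primes, and let $\mathcal C$ be a colour class or a fine colour class in $\prod_{i\in V}X_i$. Let
\[
\Phi(M)=\sum_{(e,c)}e^TMc+2\sum_aa^TMa
\]
be a sum of at most $L^3$ terms, with $(e,c)$ admissible and $a$ as in Theorem~\ref{tOdd}. The second sum is empty unless $\mathcal C$ is fine. Suppose that some element of Lemma~\ref{lComm}, of type $1$, $2$ or $3$ if $\mathcal C$ is fine, satisfies
\[
\Theta(\hh):=\sum_{(e,c)}\theta_{\hat e,c}(\hh)+\sum_a\tfrac12\theta_{2a,2a}(\hh)\equiv1\bmod2.
\]
Then $f=\mathbf1_{\mathcal C}\,\ee(\Phi(M)/2^{m+1})$ has mean $O(\exp(-L^9))$ on $\prod_{i\in V}X_i$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lCS}, with $V$ in increasing order. The $j$-th interval then has left endpoint $z_j\ge\exp(2^{m+j}L^{10})$. Fix $x^0$. A point $x$ disjoint from $x^0$ spans a cube with top $x$. Put
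\[
g(x)=\ee\Big(\tfrac12\sum_{(e,c)}\big(\theta_{\hat e,c}(F_{q^0})+\theta_{\hat e,c}(F_{q^1})\big)+\tfrac14\sum_a\big(\theta_{2a,2a}(F_{q^0})+\theta_{2a,2a}(F_{q^1})\big)\Big)
\]
if the base lies in $\mathcal C$ and \eqref{eTop1} holds, together with \eqref{eTop2} in the fine case. Put $g(x)=0$ for all other $x$. By Theorems~\ref{tEven} and~\ref{tOdd} and Proposition~\ref{pTop}, $\square f(x^0,x)$ equals $g(x)$ times the product of $\mathbf1_{\mathcal C}$ over the vertices other than the top. Each of these vertices omits a coordinate of $x$. This gives (i).

Let $y^0,y^1$ be disjoint. For $q^1\ne q^0$, each factor $g(y^\eta,q^1)$ is either identically zero or a function of $F_{q^1}$ that descends. Their product factors through a field of degree $2^{O(4^mL^3)}\le z_m^{1/100}$ with $O(L)$ ramified primes.

Form $\hh$ with the primes of $y^1$, and multiply $F_{q^1}$ on the right by $\hh$. If $\eta_i=0$ for some $i$, then the factor indexed by $\eta$ is unchanged, because its field is unramified at $y_i^1$. Consider the remaining factor. Condition \eqref{eTop1} is preserved since $\hh$ lies in the Frattini subgroup, and it implies that $\psi_c(F_{q^1})$ is even. By Lemma~\ref{lComm}, condition \eqref{eTop2} is preserved and the factor changes sign. So the product has mean zero, and Lemma~\ref{lCheb} gives (ii) with $\epsilon\ll z_m^{-1/25}$. Hence $|\EE f|^{2^m}\le\exp(-2^mL^{10}/20)$.
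\end{proof}

\begin{proof}[Proof of Proposition~\ref{pChar}]
Suppose first that $k=2$. Then $\Xi(\Lambda)=\ee(\frac14\sum\xi_{rs}a_r^TMa_s)$ with $\xi\not\equiv0\bmod2$. Take $V=\{q\}$. Lemma~\ref{lCancel} applies with an element of type $0$, unless the matrix $\sum\xi_{rs}a_ra_s^T$ is alternating modulo $2$.

In that case it has rank at least two, so by (G1) it has a non-zero row $q'\in T'$. Add $(1,\dots,1)$ to those left and right vectors that are non-zero at $q'$, including the coordinate $-1$ for left vectors, and reduce modulo $2$. By Proposition~\ref{pCl} this changes no $a_r^TMa_s$ modulo $4$. The new matrix has a non-zero row $-1$, so it is not alternating. We conclude with $V=\{q'\}$.

Now let $k\ge3$. Call the index $0$ \emph{special}, and also the index $1$ if $W_0\ne0$. Call the other indices \emph{ordinary}. The $a_r$ with $r$ ordinary are independent on $T'$. Put $\tilde e_r=e_r$ and $\tilde c_r=c_r$ for special $r$, and $\tilde e_r=2e_r$ and $\tilde c_r=2c_r$ for ordinary $r$. Every pair $(\tilde e_r,\tilde c_s)$ is admissible for any $V\subseteq T$ containing $q$. Write
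\[
\Xi(\Lambda)=\ee\Big(2^{-t}\sum\xi_{rs}\tilde e_r^TM\tilde c_s\Big),
\]
where the integers $\xi_{rs}$ are not all even, and $\xi_{rs}=0$ if $\Xi$ does not depend on $\Lambda_{rs}$. Then $3\le t\le k+2$.

Call $\Xi$ \emph{symmetric} if $\xi\bmod2$ is a symmetric matrix supported on ordinary indices. In this case $t\ge4$, and we put $m=t-2$ and use fine colours. Otherwise put $m=t-1$ and use colours. Thus $2\le m\le|T|$.

Below we choose an element $\hh$ whose indices depend only on $A$, $u$ and $\xi$. Take $I\subseteq T'$ of size $m-1$ containing its variable indices, and freeze the primes outside $V=I\cup\{q\}$. There are $\exp(O(L^3))$ classes, so we may treat each separately. Fix a point of the class, let $e_r,c_s$ be its vectors, and let $Z$ be the change in $M$ from this point to another point of the class.

The vectors $Z\tilde c_s$ and $\tilde e_r^TZ$ are divisible by $2^{m-1}$ in the coordinates $I$, and by $2^m$ in the fixed coordinates. For fine colours and ordinary indices they are divisible by $2^m$ in both. So the second term of \eqref{eSchur} does not affect $\Xi$ if $m\ge3$. Every symmetric matrix over $\FF_2$ is a sum of matrices $vv^T$. Hence, for $m\ge3$, the function $\Xi(\Lambda)$ on the class is a constant times $\ee(\Phi(M)/2^{m+1})$, where
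\[
\Phi(M)=\sum\xi'_{rs}\tilde e_r^TM\tilde c_s+2\sum_aa^TMa
\]
and the integers $\xi'_{rs}$ and the vectors $a\in W$ depend only on $\xi$ and $A$. If $\Xi$ is not symmetric, then $\xi'=\xi$ and the second sum is empty. If $\Xi$ is symmetric, then $\sum aa^T$ is non-zero on $T'\times T'$. For $m\ge3$ the vector $u$ is constant on each class.

If $m=2$, then $k\ge3$ forces $W_0\ne0$, with $\xi'_{01}$ or $\xi'_{11}$ odd. Let $I=\{j\}$, and put $z=(Zc_1)_j/2$ and $z_r=(e_r^TZ)_j/2$ modulo $2$. By \eqref{eSchur}, the formula for $\Xi(\Lambda)$ now has the extra factor
\begin{equation}\label{eExtra}
(-1)^{\beta_jz(\xi'_{01}z_0+\xi'_{11}z_1)},
\end{equation}
and $u$ depends only on $z+z_1$. Up to a constant, multiplying by $(-1)^z$ or $(-1)^{z_r}$ amounts to adding the pair $(2\delta_j,c_1)$ or $(e_r,2\delta_j)$ to $\Phi$.

It remains to find $\hh$ with $\Theta(\hh)=1$. If $W_0\ne0$, let $l$ be an index in the support of $a_1$, and note that $u_j=(\hat e_{1,j}+c_{1,j})/2$ for $j\in I$.

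\emph{Case 1: $W_0\ne0$ and $\xi'_{01}$ is odd.} Type $1$ gives $\Theta(\hh)=1$. For $m=2$, expand \eqref{eExtra} and the condition on $u$ into characters of $(z,z_0,z_1)$. The added pairs do not change $\Theta(\hh)$. In the remaining cases we assume that $\xi'_{01}$ is even if $W_0\ne0$.

\emph{Case 2: $m=2$.} Then $\xi'_{11}$ is odd. Split the class according to $z+z_1$, and take the reference point in the half under consideration. The indicator of this half times \eqref{eExtra} equals $\frac12(1+(-1)^{z+z_1})(-1)^{\beta_jz}$. For type $3$, each of the pairs $(2\delta_j,c_1)$ and $(e_1,2\delta_j)$ contributes $1$. So both resulting terms have
\[
\Theta(\hh)=u_j+1+\beta_j+w_j,
\]
where $w\in W$ depends only on $\xi'$. As $u+u^*\notin W|_{T'}$, this equals $1$ for some $j\in T'$.

\emph{Case 3: $m\ge3$, and $\Xi$ is symmetric or row $0$ of $\xi'$ has an odd entry.} Put $w=\sum_s\xi'_{0s}a_s$. Type $2$ gives $\Theta(\hh)=H_{ij}$, where $H_{ij}=\sum_aa_ia_j+w_j$. Suppose that $H_{ij}=0$ for all distinct $i,j\in T'$. The rows of $H$ lie in $W|_{T'}$, so $H=0$ by (G2). If some $w_j=1$, then column $j$ shows that $(1,\dots,1)\in W|_{T'}$, contrary to (G2). So both $w$ and $\sum aa^T$ vanish on $T'$, which contradicts the hypothesis of this case.

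\emph{Case 4: $m\ge3$, $\Xi$ is not symmetric, and row $0$ of $\xi$ is even.} Modulo $2$ write
\[
\sum\xi_{rs}a_ra_s^T=x\,a_1a_1^T+a_1w^T+w'a_1^T+H,
\]
where $w$, $w'$ and $H$ involve only ordinary indices. The first three terms are absent if $W_0=0$. If $x=1$ or $w\ne w'$, then type $3$ gives $\Theta(\hh)=xu_j+w_j+w'_j$. This equals $1$ for some $j\in T'$, as $u\notin W|_{T'}$.

Otherwise consider the alternating matrix
\[
H'=uw^T+wu^T+H+H^T\quad\text{on }T'\times T'.
\]
If $w\ne0$, a linear form that kills $W|_{T'}$ but not $u$ shows that $H'\ne0$. If $w=0$, then $H'\ne0$ because $\Xi$ is not symmetric. Type $4$ gives $\Theta(\hh)=H'_{ij}$ for $m=3$, which suffices. For $m\ge4$ it gives $H'_{ij}+H'_{i'j}$ with $i,i',j$ distinct. If these all vanished, every off-diagonal entry of $H'$ would be $1$, and $H'$ would have rank at least $|T'|-1$. But its rank is at most $n+1<|T'|-1$.
\end{proof}

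\section{The sign of the secondary term}\label{sConst}
We complete the proof of Theorem~\ref{Thm1} with a crude explicit estimate.

\begin{prop}
We have $S<0.96$. In particular $\kappa>0$.
\end{prop}

\begin{proof}
We switch the primes on gradually. Let $u\ge20$, $x=e^u$ and $f(u)=e^{-u}/u$. Then $f''(u)=m(u)/x$ with $m(u)=u^{-1}+2u^{-2}+2u^{-3}$. Define a multiplicative function $h_u$ by $h_u(p^*)=h(p^*)$ for $p\le17$, by $h_u(p)=0$ for $p>x$, and otherwise by
\[
h_u(p)=h(p)\,p\log p\int_{\log p}^u(t-\log p)f''(t)\,dt.
\]
By Taylor's formula $0\le h_u(p)\le h(p)$ and $\sum_{17<p\le x}(h(p)-h_u(p))\ll1/u$. Put
\[
S(u)=\sum_{a,b\in\DD}\leg abh_u(a)h_u(b),\qquad Z_b(u)=\prod_p\Big(1+\leg bph_u(p^*)\Big).
\]
Then $S(u)-S_x\ll u^{-1/2}$, so $S(u)\to S$. We first show that, for $b\in\DD\cup\{1\}$,
\begin{equation}\label{eExpl}
\left|\frac4{m(u)}\frac{Z_b'(u)}{Z_b(u)}-\mathbf1_{b=1}\right|\le0.93\,e^{-u/8}\max(\log b,\tfrac13).
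\end{equation}

Consider $L(s,\chi_b)L(s,\chi_{-b})$, a Hecke $L$-function over $\Q(i)$ of conductor at most $4b^2$. Let $\rho$ run over its non-trivial zeros, so that $\frac18\le\operatorname{Re}\rho\le\frac78$. The explicit formula with weight $\log(x/n)$ gives
\[
\left|\frac{4x}{m(u)}\frac{Z_b'(u)}{Z_b(u)}-\mathbf1_{b=1}x\right|\le\sum_\rho\frac{x^{\operatorname{Re}\rho}+3u}{|\rho|^2}+10\sqrt x.
\]
The last term covers the prime powers, the primes $p\le17$, the trivial zeros, and the replacement of $ph(p)/(1\pm h_u(p))$ by $\frac12$. Hadamard's formula at $s=2$, with $-\zeta_{\Q(i)}'/\zeta_{\Q(i)}(2)=0.48\ldots$, shows that $\sum_\rho\operatorname{Re}(2-\rho)^{-1}$ is at most $\log b-0.23$ for $b>1$, and at most $0.3$ for $b=1$.

Pair $\rho$ with $\rho'=1-\bar\rho$. If $\sigma=\operatorname{Re}\rho$, then
\[
\frac{x^\sigma}{|\rho|^2}\le\varphi(\sigma)\operatorname{Re}\Big(\frac1{2-\rho}+\frac1{2-\rho'}\Big),\qquad\varphi(\sigma)=x^\sigma\frac{(2-\sigma)(1+\sigma)}{3\sigma^2}.
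\]
The function $\varphi$ increases on $[\frac18,\frac78]$, and $\varphi(\frac78)+\varphi(\frac12)<0.921x^{7/8}$. The terms $3u/|\rho|^2$ add less than $0.001x^{7/8}$ to this coefficient, and $10\sqrt x<0.006x^{7/8}$. This proves \eqref{eExpl}.

Write $Z_1=Z_0Z$, where $Z_0=1.23208\ldots$ is the factor from $p\le17$. The Meissel--Mertens constant for the primes congruent to $1$ modulo $4$ is $-0.28674\ldots$, see \cite{LZ}. Hence $\lim(\log Z(u)-\frac14\log u)\le-0.3112$. Integrating \eqref{eExpl} for $b=1$ from $u$ to $\infty$ gives
\[
\log Z(u)\le\tfrac14(\log u-2/u)-0.308.
\]
So $Z(20)\le1.516$ and $Z_1(u)^2\le0.82\sqrt u$.

Next we bound $S(20)$. In $\sum_{a,b\ge1}\leg abh_u(a)h_u(b)$, fix the parts of $a$ and $b$ prime to $2\cdot5\cdot13\cdot17$. The remaining sum is a multilinear polynomial in eight signs. It is positive and increasing in each sign, because $\prod_{p\le17}(1+2h(p^*))<2$. When all signs are $+1$ it equals
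\[
1+2\big(\tfrac1{17}+\tfrac1{11}+\tfrac1{27}+\tfrac1{35}\big)+\tfrac4{35}\big(\tfrac1{17}+\tfrac1{27}\big)+\tfrac8{17\cdot11\cdot27}<1.4433.
\]
Therefore $S(20)\le1.4433Z(20)^2-2Z_0Z(20)+1<0.582$.

Finally, by symmetry and \eqref{eExpl},
\[
S'(u)=2\sum_{b\in\DD}h_u(b)Z_b'(u)\le0.465\,m(u)E(u)Z_1(u)^2e^{-u/8},\qquad E(u)=\sum_p\frac{h_u(p^*)\log p^*}{1+h_u(p^*)}.
\]
By \cite[Theorem~2]{RR}, we have $\sum_{p\le t,\,p\equiv1\,(4)}\log p\le t/2+2.08\sqrt t$ for $t\le10^{10}$. The primes $p\le17$ contribute less than $0.42$ to $E$, so partial summation gives $E(20)\le0.42+4.68=5.1$. By \eqref{eExpl}, $E'(u)\le uZ_1'(u)/Z_1(u)\le0.284$. Hence $m(u)E(u)\le0.284$ for all $u\ge20$. By Jensen's inequality $\int_{20}^\infty\sqrt u\,e^{-u/8}du\le8e^{-5/2}\sqrt{28}$. We conclude that
\[
S\le0.582+0.465\cdot0.284\cdot0.82\cdot8e^{-5/2}\sqrt{28}<0.96.\qedhere
\]
\end{proof}

\end{document}
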